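\documentclass[12pt]{article}

\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label={(\arabic*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}

\def\W{\mathcal{W}}
\def\FF{\mathbb{F}}
\def\Cay{\operatorname{Cay}}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\ex{\operatorname{ex}}
\def\SL{\operatorname{SL}}

\title{Examples of dense pseudorandom graphs with no triangle or $K_k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Crooked graphs are triangle-free although their edges are distributed about as evenly as possible.
We give further graphs of this kind, including much denser ones.
We show that (1) for every $k\ge3$ there are optimally pseudorandom $K_k$-free graphs of order $n$ and degree $\Theta(n^{1-1/k})$, improving the exponent $1-1/(k-1)$ of Bishnoi, Ihringer, and Pepe;
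(2) a graph with no triangle or $K_{3,3}$ can have more edges, by a constant factor, than any bipartite $K_{3,3}$-free graph of the same order;
and (3) there are infinitely many Cayley graphs of diameter $2$ with no triangle or $K_{2,5}$.
The first two examples come from spheres over finite fields on which every $k$-clique sums to zero.
The third is a Cayley graph of $(\mathbb Z/4\mathbb Z)^m$.
\end{abstract}

\section{Introduction}

An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph of order $n$ in which every adjacency eigenvalue, apart from one copy of $d$, has absolute value at most $\lambda$.
If $d\le n/2$ then $\lambda=\Omega(\sqrt d)$, and a family with $\lambda=O(\sqrt d)$ is called \emph{optimally pseudorandom}.
We write $\ex(n,\mathcal F)$ for the largest number of edges in a graph of order $n$ with no subgraph in $\mathcal F$.

Our starting point is a note of Eberhard, Taranchuk, and Timmons~\cite{ETT} on the classes $\W_t$, which consist of the $\{C_3,K_{2,t}\}$-free graphs of diameter $2$ that are not stars.
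Wood had conjectured that each of these classes is finite (see~\cite{Devillers}).
The note disproves this using the crooked graphs of~\cite{Bending,deCaen}.
It also records an observation of Mattheus: for infinitely many $n$, crooked graphs have asymptotically $\ex(n,K_{2,3})$ edges.
Both applications rest on one feature.
Crooked graphs are optimally pseudorandom, of degree about $\sqrt{2n}$, and yet they contain no triangle.

How dense can such a graph be?
A theorem of Sudakov, Szab\'o, and Vu~\cite{SSV} implies that an optimally pseudorandom $K_k$-free graph has $d=O(n^{1-1/(2k-3)})$.
The following is one of the central problems about pseudorandom graphs (see~\cite{KS,MV}).

\begin{prob}\label{prob}
Given $k\ge3$, find the largest possible degree of an optimally pseudorandom $K_k$-free graph of order $n$.
\end{prob}

For $k=3$ the answer is $\Theta(n^{2/3})$, by a construction of Alon~\cite{Alon}; see also Conlon~\cite{Conlon}.
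For general $k$, Alon and Krivelevich~\cite{AK} obtained degree $\Theta(n^{1-1/(k-2)})$.
Bishnoi, Ihringer, and Pepe~\cite{BIP} improved this to $\Theta(n^{1-1/(k-1)})$, and Mattheus and Pavese~\cite{MP} gave another construction with the same exponent.
We know of no better exponent for any $k\ge4$.
Our main result improves it for all such $k$.

\begin{thm}\label{MainThm}
Fix $k\ge3$. For infinitely many $n$ there is a $K_k$-free $(n,d,\lambda)$-graph with
\[
d=\Theta(n^{1-1/k})\qquad\text{and}\qquad\lambda=O(\sqrt d).
\]
\end{thm}

For $k=3$ this matches Alon's sharp result.
For $k=4$ it raises the exponent from $2/3$ to $3/4$, against an upper bound of $4/5$, so it does not settle Problem~\ref{prob}.

As in~\cite{AK,BIP}, adjacency is defined by a bilinear form.
The graphs in those papers avoid cliques because the Gram matrix of a clique cannot be realized in the ambient space.
We use a larger space in which cliques do exist, but have a singular Gram matrix, and we choose the form so that the vertices of every $k$-clique sum to zero.
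A single trace condition then removes all the cliques and keeps a constant proportion of the vertices.

The same construction bears on the Tur\'an problem.
Brown~\cite{Brown} and F\"uredi~\cite{Furedi} showed that $\ex(n,K_{3,3})\sim\frac12n^{5/3}$.
For bipartite graphs the maximum is asymptotic to $2^{-5/3}n^{5/3}$, where $2^{-5/3}=0.314\ldots$.
Allen, Keevash, Sudakov, and Verstra\"ete~\cite{Allen} proved that forbidding any one odd cycle of length at least $5$, in addition to $K_{3,3}$, already reduces the constant to the bipartite one.
We show that forbidding a triangle does not.

\begin{thm}\label{SecondThm}
We have
\[
\ex(n,\{C_3,K_{3,3}\})\ge\left(\frac1{2\sqrt[3]{3}}-o(1)\right)n^{5/3},
\qquad\text{where }\frac1{2\sqrt[3]{3}}=0.346\ldots.
\]
Along an infinite sequence of $n$ the constant can be raised to $2^{-4/3}=0.396\ldots$.
\end{thm}

Lastly we return to the classes $\W_t$.
In~\cite{ETT} there are infinite families of regular graphs in $\W_5$ and of Cayley graphs in $\W_7$.
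The following family improves on both at once, and it gives the analogue of Mattheus's observation for $K_{2,5}$.

\begin{thm}\label{ThirdThm}
For every odd $m\ge3$, the class $\W_5$ contains an arc-transitive Cayley graph of order $n=4^m$ with $n^{3/2}-n$ edges.
In particular $\ex(n,\{C_3,K_{2,5}\})\sim\ex(n,K_{2,5})\sim n^{3/2}$ for these $n$.
\end{thm}

We do not answer the question in~\cite{ETT} of whether $\W_3$ contains infinitely many regular graphs.

\section{Sphere graphs}

Fix $k\ge3$ and a prime $p>k$, and let $q$ be a large power of $p$.
Implied constants may depend on $k$ and $p$ but not on $q$.
Put
\[
N=k+1,\qquad c=-\frac1{k-1}\in\FF_q.
\]
Since $p$ divides neither $k$ nor $k-2$, we have $c\ne\pm1$.

Let $U$ be $\FF_q^{k-1}$ with the symmetric bilinear form whose Gram matrix has $1$ on the diagonal and $c$ elsewhere.
The determinant is $(1-c)^{k-2}/(k-1)$, so $U$ is nondegenerate.
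Let $H$ be an anisotropic plane over $\FF_q$, and let $X=U\perp H$.
Thus $X$ is a nondegenerate space of dimension $N$, whose form we write as $x\cdot y$.
The \emph{sphere graph} $\Gamma$ has vertex set
\[
S=\{x\in X:x\cdot x=1\},
\]
with $x$ adjacent to $y$ if and only if $x\cdot y=c$.
There are no loops, because $c\ne1$.

\begin{lem}\label{lem:sum}
If $x_1,\dots,x_k$ is a clique in $\Gamma$, then $x_1+\dots+x_k=0$.
\end{lem}

\begin{proof}
The vectors $x_1,\dots,x_{k-1}$ span a subspace isometric to $U$.
By Witt's theorem its orthogonal complement is isometric to $H$, and so is anisotropic.
Let $s=x_1+\dots+x_k$.
For every $i$ we have $s\cdot x_i=1+(k-1)c=0$.
Hence $s$ lies in this complement and $s\cdot s=0$.
Therefore $s=0$.
\end{proof}

Next we bound the eigenvalues of $\Gamma$.
Such bounds are known for closely related graphs on nonisotropic projective points (see~\cite{BST}), and we include a proof for the sphere.
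Let $\Tr:\FF_q\to\FF_p$ be the trace, let $\psi(a)=e^{2\pi i\Tr(a)/p}$, and let $\chi$ be the quadratic character of $\FF_q$, with $\chi(0)=0$.
Put $T_+=\FF_q^*$ and $T_-=\{u\in\FF_{q^2}:u^{q+1}=1\}$.
We use the following standard facts.

\begin{enumerate}
\item\label{F:sphere} \emph{Sums over spheres.}
In a nondegenerate space of dimension $M$ over $\FF_q$, for $r\ne0$ and every vector $\xi$,
\[
\sum_{w\cdot w=r}\psi(\xi\cdot w)=q^{M-1}1_{\xi=0}+O(q^{(M-1)/2}).
\]
Indeed, completing the square writes the error term as a Kloosterman or Sali\'e sum, of modulus at most $2\sqrt q$, times a factor of modulus $q^{M/2-1}$ (see~\cite{MMST}).

\item\label{F:weil} \emph{The Weil representation}~\cite{Gerardin}.
There is a unitary representation $\rho$ of $\SL_2(q)$ on $\mathbb C^X$ such that
\[
\rho\begin{pmatrix}a&b\\0&a^{-1}\end{pmatrix}f(x)=\chi(a)^N\,\psi\!\left(\frac{ab\,x\cdot x}{2}\right)f(ax).
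\]
For $g=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)$ with $\gamma\ne0$, the $(x,y)$ entry of $\rho(g)$ is
\[
\epsilon\,q^{-N/2}\chi(\gamma)^N\,\psi\!\left(\frac{\alpha\,x\cdot x-2\,x\cdot y+\delta\,y\cdot y}{2\gamma}\right),
\]
where $\epsilon$ has modulus $1$ and does not depend on $g$, $x$, or $y$.

\item\label{F:table} \emph{The character table of $\SL_2(q)$}~\cite[Section~5.2]{FH}.
There are $2q^2$ elements of trace $\pm2$.
Every other conjugacy class consists of all the matrices of trace $u+u^{-1}$, for some $u\in T_\pm\setminus\{1,-1\}$, and has size $q(q\pm1)$.
A nontrivial irreducible character has degree at least $(q-1)/2$, and has modulus at most $\sqrt q$ on the noncentral elements of trace $\pm2$.
Its value on the class of $u\in T_\pm\setminus\{1,-1\}$ is $a_\pm(\omega_\pm(u)+\omega_\pm(u)^{-1})$, for some constants $|a_\pm|\le1$ and characters $\omega_\pm$ of $T_\pm$.

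\item\label{F:katz} \emph{Sums over tori.}
If $c\ne\pm1$ and $\omega$ is any character of $T_\pm$, then
\[
\sum_{u\in T_\pm}\omega(u)\chi(u+u^{-1}-2c)=O(\sqrt q).
\]
This is Weil's bound for $T_+$, and Katz's estimate for Soto-Andrade sums~\cite{Katz} for $T_-$.
\end{enumerate}

Below, $J$ denotes an all-ones matrix and $\|\cdot\|$ the operator norm.

\begin{lem}\label{lem:eig}
The adjacency matrix $A$ of $\Gamma$ satisfies $\|A-J/q\|=O(q^{(k-1)/2})$.
\end{lem}

\begin{proof}
For $t\in\FF_q$ put $h(t)=1_{t=2c}$ if $N$ is even, and $h(t)=\chi(t-2c)$ if $N$ is odd. Let
\[
Z=\sum_{g\in\SL_2(q)}h(\tr g)\rho(g),
\]
and let $Z_S$ be the submatrix of $Z$ with rows and columns in $S$.

We first compute $Z_S$ from~\ref{F:weil}.
The upper triangular matrices contribute nothing, since for fixed $a$ and $x\in S$ we have $\sum_b\psi(ab/2)=0$.
For each $\gamma\ne0$ and $t\in\FF_q$ there are exactly $q$ matrices with lower left entry $\gamma$ and trace $t$.
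So for $x,y\in S$,
\begin{equation}\label{eq:entry}
Z(x,y)=\epsilon\,q^{1-N/2}\sum_th(t)\sum_{\gamma\ne0}\chi(\gamma)^N\psi\!\left(\frac{t-2\,x\cdot y}{2\gamma}\right).
\end{equation}

Since $g\mapsto h(\tr g)$ is a class function, $Z$ acts on each irreducible constituent $\pi$ of $\rho$ as a scalar,
\[
z_\pi=\frac1{\dim\pi}\sum_gh(\tr g)\tr\pi(g).
\]
A function fixed by all the $\rho\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ vanishes on $S$.
Hence functions supported on $S$ are orthogonal to the trivial constituents, and
\begin{equation}\label{eq:norm}
\|Z_S\|\le\max_{\pi\ne1}|z_\pi|.
\end{equation}

\smallskip\noindent
\textit{Case 1: $N$ is even.}
The double sum in~\eqref{eq:entry} equals $q1_{x\cdot y=c}-1$, so $Z_S=\epsilon q^{2-N/2}(A-J/q)$.
As $2c\ne\pm2$, the sum defining $z_\pi$ runs over a single class of size $q(q\pm1)$, on which the character has modulus at most $2$.
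Thus $z_\pi=O(q)$ for $\pi\ne1$, and~\eqref{eq:norm} gives $\|A-J/q\|=O(q^{N/2-1})$.

\smallskip\noindent
\textit{Case 2: $N$ is odd.}
The inner sum in~\eqref{eq:entry} is $\chi(t-2\,x\cdot y)$ times a constant of modulus $\sqrt q$. Moreover
\[
\sum_t\chi(t-2c)\chi(t-2\,x\cdot y)=q1_{x\cdot y=c}-1.
\]
So $Z_S=\epsilon'q^{(5-N)/2}(A-J/q)$ with $|\epsilon'|=1$.
Let $\pi\ne1$.
By~\ref{F:table}, the elements of trace $\pm2$ contribute $O(q^{3/2})$ to $z_\pi$, and the remaining elements contribute
\[
\sum_{\pm}\frac{q(q\pm1)a_\pm}{\dim\pi}\sum_{u\in T_\pm\setminus\{1,-1\}}\omega_\pm(u)\chi(u+u^{-1}-2c).
\]
This is also $O(q^{3/2})$, by~\ref{F:katz}.
Again~\eqref{eq:norm} gives $\|A-J/q\|=O(q^{N/2-1})$.

\smallskip
Since $N/2-1=(k-1)/2$, the lemma follows.
\end{proof}

The subgraph of $\Gamma$ that we use will only be nearly regular.
The next lemma corrects this.

\begin{lem}\label{lem:reg}
Let $F$ be a graph of order $m$ with adjacency matrix $B$, let $\eta>0$, and let $\Lambda$ be a positive integer with $\eta m\ge45\Lambda$.
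Suppose that $\|B-\eta J\|\le\Lambda$ and that every degree is within $\Lambda$ of $\eta m$.
Then there is a $(2m,d,14\Lambda)$-graph with $d=\lfloor2\eta m\rfloor-8\Lambda$ that has a homomorphism to $F$.
\end{lem}

\begin{proof}
Let $V$ be the vertex set of $F$ and put $f(x)=2\deg(x)-d$, so that $6\Lambda\le f(x)\le12\Lambda$.
We claim that there is a $0/1$ matrix $R$, with $R\le B$ entrywise, whose row $x$ and column $x$ both sum to $f(x)$ for every $x$.
Write $f(P)=\sum_{x\in P}f(x)$ and $e(P,Y)=1_P^{\mathsf T}B1_Y$.
By the max-flow min-cut theorem it is enough to check that
\[
e(P,Y)\ge f(P)+f(Y)-f(V)\qquad\text{for all }P,Y\subseteq V.
\]
By symmetry assume $|P|\le|Y|$, and put $Y'=V\setminus Y$.
The right side is $f(P)-f(Y')$, and we may assume it is positive.
Then $|Y'|<2|P|\le2|Y|$, so $|Y'|<2m/3$. Therefore
\begin{align*}
e(P,Y)&=e(P,V)-e(P,Y')\\
&\ge|P|(\eta m-\Lambda)-\eta|P||Y'|-\Lambda\sqrt{|P||Y'|}\\
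&\ge|P|(\eta m/3-3\Lambda)\ge12\Lambda|P|\ge f(P).
\end{align*}
This proves the claim.

Let $G$ be the graph on two copies of $V$ with adjacency matrix
\[
\begin{pmatrix}B&B-R\\B-R^{\mathsf T}&B\end{pmatrix}.
\]
Each copy of $x$ has degree $2\deg(x)-f(x)=d$, and identifying the two copies of $V$ is a homomorphism $G\to F$.
The row and column sums of $R$ are at most $12\Lambda$, so $\|R\|\le12\Lambda$.
The displayed matrix is therefore within $2\Lambda+12\Lambda$ of $\eta J$ in operator norm.
As $J$ vanishes on the orthogonal complement of the all-ones vector, $G$ is a $(2m,d,14\Lambda)$-graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainThm}]
Since $N\ge3$, there is a nonzero $v\in X$ with $v\cdot v=0$.
Let $F$ be the subgraph of $\Gamma$ induced by
\[
V=\{x\in S:\Tr(v\cdot x)=1\}.
\]
If $x_1,\dots,x_k$ were a clique in $F$, then Lemma~\ref{lem:sum} would give
\[
0=\Tr\bigl(v\cdot(x_1+\dots+x_k)\bigr)=k
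\]
in $\FF_p$, contrary to $p>k$.
So $F$ is $K_k$-free.

The indicator function of the condition $\Tr(v\cdot y)=1$ is $p^{-1}\sum_{j\in\FF_p}e^{-2\pi ij/p}\psi(jv\cdot y)$.
Applying~\ref{F:sphere} in $X$, we find that $m=|V|$ satisfies
\[
m=q^k/p+O(q^{k/2}).
\]
The neighbors in $\Gamma$ of a vertex $x$ are the vectors $cx+w$ with $w\in x^\perp$ and $w\cdot w=1-c^2\ne0$.
The space $x^\perp$ is nondegenerate of dimension $k$.
The orthogonal projection of $v$ onto it is nonzero, because $v$ is isotropic and $x$ is not.
Applying~\ref{F:sphere} in $x^\perp$, we find that every $x\in V$ has
\[
\deg_F(x)=q^{k-1}/p+O(q^{(k-1)/2})=m/q+O(q^{(k-1)/2}).
\]
The adjacency matrix $B$ of $F$ is a principal submatrix of $A$, so Lemma~\ref{lem:eig} gives $\|B-J/q\|=O(q^{(k-1)/2})$.

For large $q$ we may now apply Lemma~\ref{lem:reg} with $\eta=1/q$ and some $\Lambda=O(q^{(k-1)/2})$.
We obtain an $(n,d,\lambda)$-graph with
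\[
n\sim2q^k/p,\qquad d\sim2q^{k-1}/p,\qquad\lambda=O(q^{(k-1)/2}).
\]
It is $K_k$-free because it has a homomorphism to $F$.
Letting $q$ run through the powers of $p$ completes the proof.
\end{proof}

For Theorem~\ref{SecondThm} we take $k=3$.
We rewrite the construction in terms of a quadratic form, so that characteristic $2$ is allowed.

\begin{proof}[Proof of Theorem~\ref{SecondThm}]
Let $q$ be either a prime greater than $3$ or a power of $2$, and let $p$ be the characteristic of $\FF_q$.
Let $\nu$ be an anisotropic quadratic form on $\FF_q^2$, and define a nondegenerate quadratic form on $\FF_q^4$ by
\[
Q(a,b,w)=a^2-ab+b^2+\nu(w)\qquad(a,b\in\FF_q,\ w\in\FF_q^2).
\]
Write $\langle x,y\rangle=Q(x+y)-Q(x)-Q(y)$.
Let $\Gamma$ be the graph on $S=\{x:Q(x)=1\}$ in which $x$ and $y$ are adjacent when $\langle x,y\rangle=-1$.
We have $|S|=q^3\pm q$.

Two adjacent vertices span a plane isometric to the $(a,b)$-plane.
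By Witt's theorem the orthogonal complement of their span is anisotropic.
If $x,y,z$ is a triangle, then $s=x+y+z$ satisfies $\langle s,x\rangle=\langle s,y\rangle=0$ and $Q(s)=0$.
Hence every triangle sums to zero.

We next describe the neighborhood of a vertex $x$.
By Witt's theorem we may assume $x=(1,0,0)$.
The neighbors of $x$ represent, once each, the projective zeros of
\[
Q(y)-\langle x,y\rangle^2=-3a(a-b)+\nu(w),\qquad y=(a,b,w),
\]
that lie off the plane $\langle x,y\rangle=0$.
This form defines an elliptic quadric.
It has $q^2+1$ points, no three of them collinear, and at most $q+1$ of them lie on any plane.
So $x$ has degree at least $q^2-q$, and any three neighbors of $x$ are linearly independent.

Suppose that $x_1,x_2,x_3$ and $y_1,y_2,y_3$ are the two sides of a $K_{3,3}$.
Both triples are then linearly independent.
The three equations $\langle x_i,y\rangle=-1$ therefore define an affine line, which contains $y_1,y_2,y_3$.
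An affine line spans a space of dimension at most $2$, a contradiction.
Thus $\Gamma$ is $K_{3,3}$-free.

It remains to remove the triangles.
Let $I=\{1\}\subset\FF_p$ if $p=2$, and $I=\{1,\dots,\lfloor(p-1)/3\rfloor\}$ otherwise.
No three elements of $I$, with repetition allowed, sum to zero.
Put $\beta=|I|/p$.
Choose an $\FF_p$-linear map $L:\FF_q^4\to\FF_p$ uniformly at random, and let $V=\{x\in S:L(x)\in I\}$.
Then $\Gamma[V]$ is $\{C_3,K_{3,3}\}$-free.

For $x,y\in S$, the events $x\in V$ and $y\in V$ have probability $\beta$ and are independent unless $y=\pm x$.
By Chebyshev's inequality, $|V|=(\beta+o(1))q^3$ with probability $1-o(1)$.
The expected number of edges of $\Gamma[V]$ is $\beta^2e(\Gamma)$, and this number never exceeds $e(\Gamma)$.
So for some $L$ we have $|V|=(\beta+o(1))q^3$ and
\[
e(\Gamma[V])\ge\left(\frac{\beta^2}2-o(1)\right)q^5=\left(\frac{\beta^{1/3}}2-o(1)\right)|V|^{5/3}.
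\]
Powers of $2$ give $\beta=1/2$, which proves the second assertion.
Primes give $\beta\to1/3$.
The ratio of consecutive primes tends to $1$, so adding isolated vertices proves the first assertion for all $n$.
\end{proof}

\section{Cayley graphs}

We now prove Theorem~\ref{ThirdThm}.
The connection set comes from the Teichm\"uller set of a Galois ring, which also underlies the $\mathbb Z_4$-linear Preparata codes of Hammons, Kumar, Calderbank, Sloane, and Sol\'e~\cite{Hammons}.
The sums of pairs of Teichm\"uller elements are analyzed there, and we repeat the short calculation in coordinates.

\begin{proof}[Proof of Theorem~\ref{ThirdThm}]
Let $q=2^m$ with $m$ odd, so that $\Tr(1)=1$.
Make $R=\FF_q^2$ into an abelian group by setting
\[
(a,s)+(b,t)=(a+b,\ s+t+ab).
\]
Then $-(a,s)=(a,s+a^2)$, and $R\cong(\mathbb Z/4\mathbb Z)^m$.
The set
\[
D=\{(a,\sigma a^2):a\in\FF_q^*,\ \sigma\in\{0,1\}\}
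\]
is symmetric and has size $2(q-1)$.
Let $G=\Cay(R,D)$, which has $q^2(q-1)=n^{3/2}-n$ edges.
Negation and the automorphisms $(a,s)\mapsto(\mu a,\mu^2s)$ generate a group that is transitive on $D$, so $G$ is arc-transitive.

Fix $(u,v)\ne(0,0)$.
The common neighbors of $(0,0)$ and $(u,v)$ correspond to the solutions of
\begin{equation}\label{eq:paths}
(a,\sigma a^2)+(b,\tau b^2)=(u,v),\qquad a,b\in\FF_q,\quad\sigma,\tau\in\{0,1\},
\end{equation}
in which $a$ and $b$ are nonzero.
We have $b=a+u$, and the choices $(\sigma,\tau)=(0,0),(1,1),(1,0),(0,1)$ give respectively
\[
a^2+ua=v,\qquad a^2+ua=v+u^2,\qquad ua=v,\qquad ub=v.
\]

\smallskip\noindent
\textit{Case 1: $u\ne0$.}
The last two equations have one solution each.
The first has two solutions if $\Tr(v/u^2)=0$ and none otherwise.
The second has two solutions if $\Tr(v/u^2)=1$ and none otherwise.
So~\eqref{eq:paths} has exactly four solutions.

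If $(u,v)\notin D$, then no solution has $a=0$ or $b=0$, and there are four common neighbors.
If $(u,v)\in D$, then there are two solutions with $a=0$, one for each $\sigma$, and likewise two with $b=0$.
These are all four solutions, so there is no common neighbor.

\smallskip\noindent
\textit{Case 2: $u=0$.}
Here $v\ne0$.
The last two equations have no solution, and each of the first two has the unique solution $a=\sqrt v\ne0$.
There are two common neighbors.

\smallskip
Adjacent vertices of $G$ thus have no common neighbor, and nonadjacent vertices have two or four.
Hence $G\in\W_5$.
The final assertion follows from the K\H{o}v\'ari--S\'os--Tur\'an bound $\ex(n,K_{2,5})\le(1+o(1))n^{3/2}$.
\end{proof}

\section{Further remarks}

Conversely to Lemma~\ref{lem:sum}, if $x_1,\dots,x_{k-1}$ is a clique in the sphere graph, then $-(x_1+\dots+x_{k-1})$ lies on the sphere and extends it.
So every $K_{k-1}$ in this graph lies in exactly one $K_k$.
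Gowers and Janzer~\cite{GJ} use simplices on real spheres to build graphs with similar uniqueness properties.
Using a linear functional to exclude the solutions that survive an algebraic identity is an idea already present in Alon's construction~\cite{Alon}.

The proof of Theorem~\ref{MainThm} does not extend directly to a space of dimension $k+2$.
The orthogonal complement in Lemma~\ref{lem:sum} would then have dimension $3$, and every quadratic form in three variables over a finite field has a nontrivial zero.
Reaching the exponent $1-1/(k+1)$ appears to need a further idea, even for $k=4$.

The constants in Theorem~\ref{SecondThm} are still below the upper bound $1/2$.
In the graph used to prove it, each edge lies in just one triangle before any vertices are deleted, although the degree is about $n^{2/3}$.
It would be interesting to know whether these triangles can be avoided altogether, as crooked graphs avoid them in the case of $K_{2,3}$, so that $\ex(n,\{C_3,K_{3,3}\})\sim\frac12n^{5/3}$ for infinitely many $n$.

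\end{document}
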